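\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\epsilon}
\newcommand{\vphi}{\varphi}

\title{Smooth mixing actions of abelian groups of any rank\\ on every manifold of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every countable torsion-free abelian group, in particular $\Z^k$ for any $k$, has a smooth volume preserving action that is mixing of all orders on every compact connected manifold of dimension at least three.
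\end{abstract}

\section{Introduction}

By theorems of Katok \cite{K} and of Brin, Feldman and Katok \cite{BFK}, every compact connected manifold of dimension at least two carries a smooth volume preserving Bernoulli diffeomorphism. Topology is thus no obstruction to mixing for a single map. For commuting maps one is led to ask: {\it Does every manifold of dimension at least three, for instance the sphere $S^3$, carry a smooth volume preserving mixing action of $\Z^2$? Is the rank of a smooth mixing action of $\Z^k$ bounded in terms of the dimension of the manifold?}

Mixing refers here to the whole group: correlations must tend to zero along every sequence that leaves the finite subsets. We answer the first question positively and the second negatively.

\begin{theorem}\label{main}
Let $M$ be a compact connected manifold of dimension $d\geq 3$, possibly with boundary, and let $\mu$ be a probability measure on $M$ with smooth positive density. Every countable torsion-free abelian group $\Gamma\neq\{0\}$ has an action on $M$ by $\mu$-preserving $C^\infty$ diffeomorphisms that is mixing of all orders. All its elements have zero topological entropy, and any given finite subset of $\Gamma$ can be made to act arbitrarily $C^\infty$ close to the identity.
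\end{theorem}

In particular $S^3$ and the three-dimensional ball carry smooth mixing actions of all the groups $\Z^k$, and even of $\bigoplus_{\mathbb N}\Q$. Every nonzero element of these actions is mixing, so that for $k\ge 2$ there is no nontrivial rank one factor, not even a measurable one. The class of groups cannot be enlarged among countable abelian groups acting faithfully, because there are closed manifolds without nontrivial periodic maps \cite{CRW}. Note also that mixing implies mixing of all orders for one transformation, according to the recent preprint \cite{O}, but not for $\Z^2$ \cite{L}.

Our first question is the higher rank case, for the mixing property, of the problem that Fayad and Katok call phase space dependence \cite{FK2}. Ergodic actions of $\Z^k$ exist on all our manifolds, since $\Z^k$ embeds in the ergodic flows of Anosov \cite{A}. But for $k\geq 2$ these actions accumulate on the identity. The familiar mixing actions of higher rank are algebraic, or are derived from algebraic ones by surgery. Kalinin, Katok and Rodriguez Hertz \cite{KKRH} studied actions of $\Z^{d-1}$ in dimension $d\geq3$ with positive entropy and Lyapunov exponents in general position. Katok and Rodriguez Hertz \cite{KRH} then showed that such actions are essentially algebraic and do meet topological obstructions, which disproved a conjecture of \cite{KKRH}. They exist on no sphere, and for odd $d$ they force $\pi_1(M)$ to contain $\Z^d$. To our knowledge, no smooth mixing action of $\Z^2$ was known on any sphere, and no smooth mixing action of $\Z^k$ was known on any manifold of dimension at most $k$.

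The general tool for constructions of zero entropy is the approximation by conjugation method of Anosov and Katok \cite{AK}. In its usual form it needs a circle action and it produces rigid maps. Mixing in this setting goes back to the reparametrized flows of Fayad \cite{F1} on $\T^3$. They use the two alternating frequencies of Yoccoz \cite{Y}, so that one direction is stretched when the other is not. In \cite{AFK} this staggering is done with four frequencies, three of which give stretch at any time. Fayad and Katok \cite{FK1} obtained mixing on manifolds with an action of $\T^3$. Very recently Wang, Yu and Zhou \cite{WYZ} constructed mixing limits of conjugates of a rotation on the disc, the two-sphere and the tori. All these results concern one map or one flow, on a manifold with a circle action.

We also use conjugations and staggered sources of stretch, but we place the sources in disjoint regions of the manifold. An approximating action is a periodic action composed with twists, which are supported in many small thickened tori that we call shells. On a shell $D$, the element $\gamma\in\Z^k$ twists with a strength $v_D(\gamma)$, where $v_D$ is a linear form. If these forms are in general position, every large $\gamma$ stretches all the shells but at most $k-1$. This is why the rank is not limited by the dimension.

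A twist never stops stretching, but its shell is an invariant set and must eventually be destroyed. We show that one twist can be absorbed in the periodic part by an arbitrarily small perturbation, with a conjugacy supported in its shell. We can then redistribute the freed region and install new twists in it, while all the other shells keep stretching. Mixing is thus suspended only on a set of small measure at any time. The compatibility of mixing with periodic approximation on small sets was observed in \cite{F2}.

Finally, $M$ need not have a circle action, so the periodic part is defined only on a large open set and is cut off outside. The cut-off is one more twist. We absorb it in a second partial circle action, which commutes with the first one and lives on a larger set, and so on.

The absorption of a twist uses three coordinates, and we do not know whether $\Z^2$ has a smooth mixing action on a surface. Our method gives no explicit rate of mixing, and it does not apply in the real analytic category.

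\section{Notations and definitions}

\begin{itemize}
\item {\it Actions.} Let $\cD$ be the group of $\mu$-preserving $C^\infty$ diffeomorphisms of $M$. Its $C^\infty$ topology is completely metrizable. An action is a homomorphism $\gamma\mapsto T^\gamma\in\cD$. Two actions of a finitely generated group are close if they are close on a fixed set of generators. We write $\gamma\to\infty$ if $\gamma$ leaves every finite subset of the group. The action is {\it mixing of all orders} if for every $r\ge1$ and all $f_0,\dots,f_r\in L^\infty(\mu)$,
$$\int\prod_{j=0}^r f_j\circ T^{\gamma_j}\,d\mu\longrightarrow\prod_{j=0}^r\int f_j\,d\mu\qquad\text{as }\gamma_i-\gamma_j\to\infty\text{ for all } i\neq j.$$

\item {\it Coordinates.} We put $\T=\R/\Z$ and $I(\lambda)=(-\lambda/2,\lambda/2)$, which we also view as an arc of $\T$ when $\lambda<1$. All coordinates on open subsets of $M$ are smooth and carry $\mu$ to Lebesgue measure. When $d=3$, factors of dimension $d-3$ are points and cut-off functions on them equal $1$. The time one map of a vector field $X$ is $\exp(X)$. Being supported in an open set means having compact support in it.

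\item {\it Test functions.} All functions are real. We put $\eps_g=2^{-g}$. We fix finite subsets $\cA_1\subset\cA_2\subset\cdots$ of the unit ball of $C(M)$ containing the constant $1$. Their union $\cA$ is dense in the ball, and its members of zero mean are dense among the functions of zero mean in the ball.

\item {\it Gowers norms} \cite{G}. For a bounded function $F$ on $\T$ and $r\ge1$,
$$\|F\|_{U^r}^{2^r}=\int_{\T}\int_{\T^r}\prod_{\omega\in\{0,1\}^r}F(x+\omega\cdot a)\,da\,dx.$$
We have $|\int F|\le\|F\|_{U^r}$. If $l_1,\dots,l_r$ are nonzero integers and $|F_j|\le1$ for $j\geq1$, the generalized von Neumann inequality reads
\begin{equation}\label{vN}
\Big|\int_{\T^2}F_0(x)\prod_{j=1}^rF_j(x+l_jb)\,dx\,db\Big|\le\|F_0\|_{U^r}.
\end{equation}
To see it, replace $(x,b)$ by $(x-\sum l_ja_j,b+\sum a_j)$ and average over $a\in\T^r$. The $j$-th factor does not depend on $a_j$, and is eliminated by the Cauchy--Schwarz inequality.

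\item {\it The group.} We write $\Gamma$ as an increasing union of nonzero finitely generated subgroups $\Gamma_n$, $n\ge1$, with $\Gamma_{n+1}/\Gamma_n$ cyclic, possibly trivial. The group $\Gamma_1$ contains the finite set given in Theorem \ref{main}.
\end{itemize}

\section{The model actions and precise statements}

\subsection{The choice of the charts}

We use the theorem of Greene and Shiohama \cite{GS} in the following form: two smooth positive densities of the same finite mass on $\R^m$ are diffeomorphic. In particular, by way of polar coordinates, a compact annulus $[a,b]\times\T$ has an area preserving embedding in any open rectangle of larger area.

Choose inductively $0<\lambda_n<\ell_n<1$, $n\ge1$, such that
$$\lambda_n^{d-1}\geq1-\eps_{3n+3},\qquad \ell_n<\lambda_{n+1}^2,$$
and area preserving embeddings $e_n:\overline{I(\ell_n)}\times\T\to I(\lambda_{n+1})^2$.

\begin{lemma}\label{charts}
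There are open sets $V_1\subset V_2\subset\cdots$ in the interior of $M$, and coordinates
$$(s,y,\theta,\zeta)\in I(\ell_n)\times\T\times\T\times I(1)^{d-3}$$
on $V_n$, such that the coordinates $(s',y',\theta',\zeta')$ of $V_{n+1}$ are given on $V_n$ by
\begin{equation}\label{transition}
(s',\theta')=e_n(s,y),\qquad y'=\theta,\qquad \zeta'=\zeta.
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{transition} embeds $W_n=I(\ell_n)\times\T^2$ in $W_{n+1}$ and preserves volume. The increasing union $W$ of the $W_n$ is a smooth manifold of volume $1$. Applying \eqref{transition} twice, we see that $W_n$ is relatively compact in the open box
$$\{(s'',\theta'')\in I(\lambda_{n+2})^2,\ y''\in I(\lambda_{n+1})\}\subset W_{n+2}.$$
So $W$ is a union of smooth closed balls, each in the interior of the next. By the disc theorem \cite{P}, $W$ is diffeomorphic to $\R^3$, and $W\times I(1)^{d-3}$ to $\R^d$. The interior of $M$ has an open subset of full measure diffeomorphic to $\R^d$ (see \cite{K}). We conclude by the theorem of Greene and Shiohama.
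\end{proof}

The {\it plateau} of level $n$ is
$$\Pi_n=\{(s,\theta,\zeta)\in I(\lambda_n)^{d-1},\ y\in\T\}\subset V_n,\qquad \mu(\Pi_n)\geq1-\eps_{3n+3}.$$
Fix a smooth function $\chi_n(s,\zeta)$ supported in $I(\ell_n)\times I(\lambda_{n+1})^{d-3}$ and equal to $1$ on $I(\lambda_n)^{d-2}$. Fix $c_n\in C^\infty(\T)$ equal to $1$ on $I(\lambda_n)$ and {\it of zero mean}. We define a smooth divergence free vector field on $M$, supported in $V_n$, by
$$Y_n=\chi_n(s,\zeta)\,c_n(\theta)\,\partial_y.$$
On $\Pi_n$ it equals $\partial_y$. By \eqref{transition}, in the coordinates of $V_n$,
\begin{equation}\label{next}
V_n':=\{\zeta\in I(\lambda_{n+1})^{d-3}\}\subset\Pi_{n+1},\qquad Y_{n+1}=\partial_\theta\ \text{ on }V_n'.
\end{equation}

\subsection{The choice of the twists}\label{sec.shells}

A {\it shell} is an open set $D\subset M$ with coordinates $(u,x,\vphi,z)\in I\times\T\times\T\times Z$, where $I$ is a bounded open interval and $Z\subset\R^{d-3}$ is an open box, together with a vector field
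$$X_D=\beta(u)\chi(z)\,\partial_x.$$
Here $\beta\in C_c^\infty(I)$ has zero integral and $\beta'\neq0$ almost everywhere on a compact interval $J\subset I$, while $\chi\in C_c^\infty(Z)$ equals $1$ on a compact box $Z'$. The {\it core} of $D$ is
$$K_D=J\times\T\times\Xi,\qquad \Xi=\T\times Z',$$
and we write $\xi=(\vphi,z)\in\Xi$. Any $J=[a,b]\subset I$ is possible: take for $\beta$ the derivative of $\exp(-1/((u-a)(b-u)))$, extended by zero. Thus the core can fill as much of $D$ as we wish. For $p\in D$, we denote by $\|F\|_r(p)$ the $U^r$ norm of the restriction of $F$ to the $x$-circle through $p$.

\begin{definition}
A shell is {\em horizontal at level $n$} if $D\subset\Pi_n$ and $Y_n=\partial_\vphi$ on $D$. It is {\em vertical at level $n$} if $D=\{s\in I,\ \zeta\in I(\lambda_n)^{d-3}\}\subset V_n$ with $I\subset I(\lambda_n)$, and $(u,x,\vphi,z)=(s,y,\theta,\zeta)$.
\end{definition}

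In both cases $D$ is invariant under the flow of $Y_n$, and $X_D$ commutes with $Y_n$. By \eqref{next}, {\it a shell that is vertical at level $n$ is horizontal at level $n+1$.}

\begin{definition}
Let $\Lambda$ be a free abelian group of finite rank. A {\em model} of level $n$ is an action of $\Lambda$ given in the form
$$S^\gamma=\exp\Big(\alpha(\gamma)Y_n+\sum_D v_D(\gamma)X_D\Big).$$
The sum is over finitely many disjoint shells, each horizontal or vertical at level $n$, and $\alpha$ and the {\em speeds} $v_D$ are homomorphisms $\Lambda\to\Q$. An {\em approximant} is an action $HSH^{-1}$, where $S$ is a model and $H\in\cD$.
\end{definition}

A {\it $\theta$-slab}, respectively an {\it $s$-slab}, is the part of $\Pi_n$ where $\theta$, respectively $s$, lies in a given open subinterval of $I(\lambda_n)$. A {\it cell} of level $n$ is a slab or a horizontal shell. A finite family of disjoint shells {\it fits} a cell $O$ in either of two cases: the shells are horizontal and contained in $O$; or $O$ is the $s$-slab over an interval $I_0$, and the shells are vertical with $I\subset I_0$. In both cases $K_D\cap O=J\times\T\times\Xi^*$ for a subset $\Xi^*$ of $\Xi$.

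Every cell is fitted by horizontal shells of arbitrarily small measure whose cores cover all but an arbitrarily small part of it. Indeed, $O$ is the product of the $y$-circle with an open set in the variables $(s,\theta,\zeta)$. We nearly fill this open set with small disjoint boxes $R\times Z$, embed in each rectangle $R$ an annulus of nearly full area with coordinates $(u,x)$, and put $\vphi=y$, $z=\zeta$. Given a finite partition of $\Pi_n$ into slabs (up to a null set), we can ask that each shell lie in one slab. An $s$-slab is also fitted by arbitrarily small vertical shells whose cores nearly cover it: it suffices to subdivide its interval.

\subsection{Three operations on models}

The following propositions are proved in Section \ref{sec.conj}.

\begin{proposition}[Removal of a shell]\label{removal}
Let $D$ be a horizontal shell of a model $S$. There are $h\in\cD$ supported in $D$, and a model $S'$ obtained from $S$ by deleting $D$ and replacing $\alpha$ by some $\alpha'$, such that $\alpha'$ is arbitrarily close to $\alpha$ and $hS'h^{-1}$ is arbitrarily close to $S$.
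\end{proposition}

\begin{proposition}[Change of level]\label{level}
Let $S$ be a model of level $n$ whose shells are all vertical. There are $h\in\cD$ and a model $S'$ of level $n+1$, with the same shells and speeds, such that $hS'h^{-1}$ is arbitrarily close to $S$. On each shell, $h$ has the form $(u,x,\vphi,z)\mapsto(u,x+w(\vphi),\vphi,z)$.
\end{proposition}

\begin{proposition}[Redistribution of a cell]\label{redistribution}
Let $O$ be a cell of level $n$, fitted by a family of shells $D$. Let $q,r\geq1$ and $\delta>0$, and let $\cF$ be a finite set of bounded measurable functions of zero mean on $O$. There is $h\in\cD$, supported in $O$ and commuting with $\exp(Y_n/q)$, such that
$$\sum_D\int_{K_D\cap O}\|F\circ h\|_r\,d\mu<\delta\qquad\text{for all }F\in\cF.$$
\end{proposition}

\subsection{Decay of correlations for the limit action}

\begin{theorem}\label{precise}
There is an action $T$ of $\Gamma$, a limit of approximants, that is arbitrarily close to the trivial action on $\Gamma_1$ and has the following properties.
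\begin{enumerate}
\item For every $\gamma\in\Gamma$, $\frac1m\log\|DT^{m\gamma}\|_\infty\to0$ as $m\to+\infty$.
\item For every $r\ge1$ and all $f_0,\dots,f_r\in\cA$ with $\int f_0\,d\mu=0$,
$$\int f_0\prod_{j=1}^r f_j\circ T^{\gamma_j}\,d\mu\longrightarrow0\qquad\text{as }\gamma_1,\dots,\gamma_r\to\infty.$$
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The second property extends to all bounded functions by scaling and approximation in $L^{r+1}$. Translating the times so that $\gamma_0=0$, and subtracting from $f_0$ its mean, we get mixing of all orders by induction on $r$. The entropy vanishes by the first property and the inequality $h_{\rm top}(f)\le d\log^+\|Df\|_\infty$, applied to $f=T^{m\gamma}$.
\end{proof}

\section{Twists and their stretch on a core}

The next estimate is uniform in the phases $\psi_j$. This allows it to survive the perturbations that are made while a shell is in place.

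\begin{proposition}\label{stretch}
Let $\beta$ be smooth, with $\beta'\neq0$ almost everywhere on a compact interval $J$. Let $\cC$ be a compact subset of $C(J\times\T)$, and let $r\ge1$, $\delta>0$. There is $\tau>0$ such that
$$\Big|\int_{J\times\T}F_0(u,x)\prod_{j=1}^rF_j\big(u,x+t_j\beta(u)+\psi_j\big)\,du\,dx\Big|\le\int_J\|F_0(u,\cdot)\|_{U^r}\,du+\delta$$
whenever $F_0,\dots,F_r\in\cC$, and $|F_j|\le1$, $\psi_j\in\T$, $|t_j|\geq\tau$ for $1\le j\le r$.
\end{proposition}

\begin{proof}
Suppose that the inequality fails along a sequence of data for which all the coordinates of $t=(t_1,\dots,t_r)$ tend to infinity in absolute value. By compactness, after passing to a subsequence and halving $\delta$, we may assume that the $F_j$ and the $\psi_j$ are fixed. We absorb $\psi_j$ in $F_j$. By a diagonal argument we may also assume that $m\cdot t$ has a limit in $[-\infty,+\infty]$ for each $m\in\Z^r$.

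The vectors $m\in\Q^r$ for which $m\cdot t$ stays bounded form a subspace that contains no vector of the standard basis. Hence there is $l\in\Z^r$ orthogonal to this subspace, with all $l_j\neq0$. For $w\in\T^r$ put
$$G(u,w)=\int_\T F_0(u,x)\prod_{j=1}^rF_j(u,x+w_j)\,dx,\qquad \bar G(u,w)=\int_\T G(u,w+bl)\,db.$$
The integral to be estimated is $\int_JG(u,\beta(u)t)\,du$. By \eqref{vN}, $|\bar G(u,w)|\le\|F_0(u,\cdot)\|_{U^r}$ for all $w$.

By Fej\'er's theorem, $G-\bar G$ is a uniform limit of finite sums of terms $a(u)e^{2\pi i m\cdot w}$, with $a$ continuous and $m\cdot l\neq0$. For these $m$ we have $|m\cdot t|\to\infty$. The image under $\beta$ of Lebesgue measure on $J$ is absolutely continuous, so the Riemann--Lebesgue lemma gives
$$\int_Ja(u)e^{2\pi i(m\cdot t)\beta(u)}\,du\longrightarrow0.$$
Thus $\int_J(G-\bar G)(u,\beta(u)t)\,du\to0$, which is a contradiction.
\end{proof}

\begin{lemma}\label{cosine}
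For $\tau,\delta>0$ there is $\tau'>0$ such that, if $|v|+|A|\geq\tau'$, then the set $\{\vphi\in\T:|v+A\cos(2\pi q\vphi+b)|<\tau\}$ has measure at most $\delta$, for every integer $q\geq1$ and every $b\in\R$.
\end{lemma}

\begin{proof}
The measure does not depend on $q$ or $b$. On this set the cosine lies in an interval of length $2\tau/|A|$, so there is $A_0$ such that the measure is at most $\delta$ when $|A|\geq A_0$. If $|A|<A_0$ and $\tau'=\tau+2A_0$, the set is empty.
\end{proof}

\section{The inductive construction}

We start from the trivial action of $\Gamma_1$, viewed as an approximant of level $1$ with $H={\rm id}$, $\alpha=0$ and no shell. We modify it by a sequence of operations. Each one changes the action of the current group as little as we wish, and some extend the action to a larger group. By completeness we can therefore arrange that the approximants converge, for every $\gamma\in\Gamma$, to an action $T$. Moreover, at any moment we may prescribe a neighborhood of the current approximant and require the restriction of $T$ to lie in it. We do so at the start, to keep $T$ close to the trivial action on $\Gamma_1$.

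Whenever one of Propositions \ref{removal}--\ref{redistribution} provides a map $h$, the conjugacy $H$ is replaced by $Hh$.

\subsection{Stages and sweeps}

A {\it sweep} is given by finitely many disjoint cells, such that every existing shell is horizontal and lies in one of them. The cells are treated one after the other, and the treatment of a cell is called a {\it step}. It removes the shells contained in the cell and creates new shells that fit the cell.

Stage $n\geq1$ begins with an approximant of level $n$ for $\Gamma_n$ whose shells are horizontal. It consists of five operations.
\begin{enumerate}
\item {\it Sweep $3n$.} The cells are the existing shells. The new shells are horizontal, and each lies in a cell of the next sweep.
\item {\it Extension} from $\Gamma_n$ to $\Gamma_{n+1}$, as described in Section \ref{sec.ext}.
\item {\it Sweep $3n+1$.} The cells are $2^{3n+1}$ equal $\theta$-slabs partitioning $\Pi_n$. The new shells are horizontal, and each lies in a cell of the next sweep.
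\item {\it Sweep $3n+2$.} The cells are $2^{3n+2}$ equal $s$-slabs partitioning $\Pi_n$. The new shells are vertical.
\item {\it Change of level}, by Proposition \ref{level}.
\end{enumerate}
Sweep $3$ is void, and from now on we consider sweeps $g\geq4$. A shell created in sweep $g$ is removed in sweep $g+1$. A new shell meets no cell of its sweep other than the one it fits, so the shells remain disjoint.

\subsection{One step}

We number the steps of all the sweeps consecutively by $\nu$, and write $\nu\in g$ if step $\nu$ belongs to sweep $g$. Let $O_\nu$ be its cell. Let $T_\nu=HSH^{-1}$ be the approximant at the {\it beginning} of the step, $\Lambda$ its group and $k$ the rank of $\Lambda$. We put
$$C_\nu=H(O_\nu),\qquad \langle F\rangle_\nu=\frac1{\mu(C_\nu)}\int_{C_\nu}F\,d\mu.$$
Every map $h$ used during a sweep is supported in one of its cells. Hence $C_\nu=H(O_\nu)$ holds for all the values that $H$ takes from the beginning to the end of the sweep. In particular the sets $C_\nu$, $\nu\in g$, are disjoint.

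\medskip
\noindent{\it (a) Times and test functions.} Choose a finite set $E_\nu\subset\Lambda$ that contains $E_{\nu-1}$ and the set $E'_{\nu-1}$ defined in (d) below (both are empty at the first step). We make these choices so that $\bigcup_\nu E_\nu=\Gamma$. We require of the limit action that
\begin{equation}\label{close}
\|f\circ T^\gamma-f\circ T_\nu^\gamma\|_\infty\le\eps_g\qquad(f\in\cA_g,\ \gamma\in E_\nu).
\end{equation}
The fields $Y_n$ and $X_D$ generate commuting shears, so $\|DT_\nu^{m\gamma}\|_\infty$ grows at most polynomially in $m$. We can thus choose $m_\nu\geq1$ and also require that
\begin{equation}\label{growth}
\log\|DT^{m_\nu\gamma}\|_\infty\le\eps_g\,m_\nu\qquad(\gamma\in E_\nu).
\end{equation}
Let $\cF_\nu$ be the finite set of all functions $f_0\prod_{j=1}^rf_j\circ T_\nu^{\gamma_j}$ with $0\le r\le g$, $f_j\in\cA_g$ and $\gamma_j\in E_\nu$.

\medskip
\noindent{\it (b) Removal.} Remove one by one the shells contained in $O_\nu$, by Proposition \ref{removal}. The model now equals $\exp(\alpha(\gamma)Y_n)$ on $O_\nu$. Fix $q\ge1$ with $q\alpha(\Lambda)\subset\Z$.

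\medskip
\noindent{\it (c) Redistribution.} As in Section \ref{sec.shells}, choose shells $D_1,D_2,\dots$ of the required type that fit $O_\nu$ and satisfy
\begin{equation}\label{small}
\mu(D_i)\le\frac{\eps_g}{k}\,\mu(O_\nu),\qquad\sum_i\mu(K_{D_i}\cap O_\nu)\geq(1-\eps_g)\,\mu(O_\nu).
\end{equation}
Apply Proposition \ref{redistribution} with $r=g$ to the functions $F\circ H-\langle F\rangle_\nu$, $F\in\cF_\nu$. The map $h$ commutes with the model, so the action does not change. For a new shell $D$, let $\iota_D$ be the restriction to $K_D$ of the updated conjugacy $H$. We obtain
\begin{equation}\label{uniform}
\sum_i\int_{K_{D_i}\cap O_\nu}\big\|F\circ\iota_{D_i}-\langle F\rangle_\nu\big\|_g\,d\mu\le\eps_g\,\mu(O_\nu)\qquad(F\in\cF_\nu).
\end{equation}

\medskip
\noindent{\it (d) Creation.} Identify $\Lambda$ with $\Z^k$ and add the shells $D_i$ to the model, with speeds
\begin{equation}\label{speeds}
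v_{D_i}(a_0,\dots,a_{k-1})=\rho\,(a_0+a_1i+\dots+a_{k-1}i^{k-1}).
\end{equation}
The rational number $\rho>0$ is as small as we wish. Any $k$ of these speeds are linearly independent.

For each new shell $D$, apply Proposition \ref{stretch} with $r=g$ and $\delta=\eps_g|J|$ to the compact family of functions
$$(u,x)\mapsto G\circ\iota_D(u,x,\xi),\qquad\xi\in\Xi,\quad G\in\cA_g\cup\{F-\langle F\rangle_\nu:F\in\cF_\nu\}.$$
Let $\tau_\nu$ be the largest of the resulting thresholds. Let $\tau'_\nu$ be given by Lemma \ref{cosine} for $\tau_\nu$ and $\eps_g$. Finally put
$$E'_\nu=\{\gamma\in\Lambda:\ |v_{D_i}(\gamma)|<\tau'_\nu\text{ for at least $k$ indices }i\}.$$
This set is finite, by linear independence. This ends the step.

\subsection{The extension of the group}\label{sec.ext}

After sweep $3n$ all the shells are horizontal. Let $k$ be the rank of $\Gamma_n$, and let $\tau'$ be the largest $\tau'_\nu$ in this sweep ($\tau'=0$ if it is void). If $\Gamma_{n+1}=\Gamma_n$ we do nothing.

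Suppose that $\Gamma_{n+1}=\Gamma_n\oplus\Z e$. We put $\alpha(e)=0$, and $v_{D_i}(e)=Li^k$ for the $i$-th shell of each step, where $L$ is a large integer. Let $\gamma\in\Gamma_n$ and $m\neq0$. By \eqref{speeds}, $v_{D_i}(\gamma+me)$ is a polynomial in $i$ of degree $k$ with leading coefficient $mL$. By Lagrange interpolation, the largest of its absolute values at any $k+1$ of our finitely many indices is at least $cL$, where $c>0$ does not depend on $\gamma,m,L$. We take $L>\tau'/c$. Then for each element of $\Gamma_{n+1}\setminus\Gamma_n$, at most $k$ shells of each step have speed smaller than $\tau'$ in absolute value.

Suppose now that $\Gamma_n$ has finite index $p\geq2$. Choose a basis $b_1,\dots,b_k$ of $\Gamma_{n+1}$ such that $pb_1,b_2,\dots,b_k$ is a basis of $\Gamma_n$. Extend $\alpha$ and the speeds linearly. Take a large integer $q$ and change each $\alpha(b_i)$ by at most $1/q$, so that
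$$q\alpha(b_1)\in\tfrac1p+\Z,\qquad q\alpha(b_i)\in\Z\quad(i\ge2).$$
Then $q\alpha(\gamma)\in\Z$ if and only if $\gamma\in\Gamma_n$. Replace $H$ by $Hh$, where
\begin{equation}\label{root}
h=\exp\big(L\sin(2\pi q\vphi)X_D\big)\quad\text{on each shell }D,
\end{equation}
and $h$ is the identity elsewhere. This map commutes with $S^\gamma$ for $\gamma\in\Gamma_n$, so we are free to choose $L$. Let $E''$ be the finite set of $\gamma\in\Gamma_{n+1}\setminus\Gamma_n$ such that $|v_D(\gamma)|<\tau'$ for at least $k$ shells created in the same step. We take $L$ so large that
\begin{equation}\label{amplitude}
2L\,|\sin(\pi q\alpha(\gamma))|>\tau'\qquad(\gamma\in E'').
\end{equation}
We keep the changes of $\alpha$ during sweep $3n+1$ so small that \eqref{amplitude}, with these values of $q$ and $L$, remains true throughout that sweep.

\subsection{The stretch persists until removal}

For a shell $D$ created at step $\nu$, put $P_D=\iota_D(K_D\cap O_\nu)\subset C_\nu$. Let $U_g$ be the union of the disjoint sets $P_D$ over the shells created in sweep $g$. Then
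\begin{equation}\label{cover}
\mu(C_\nu)\le\eps_g\quad(\nu\in g),\qquad\mu(U_g)\geq1-5\eps_g.
\end{equation}
Indeed, when the cells are slabs, the first inequality is clear and \eqref{small} gives $\mu(U_g)\ge1-2\eps_g$. When $g=3n$, the cells are the shells of sweep $g-1$. They have measure at most $\eps_{g-1}^2$ and total measure at least $1-2\eps_{g-1}$, and we use \eqref{small} again.

\begin{proposition}\label{persist}
Let $D$ be created at step $\nu\in g$ and removed at step $\nu'$. Then $\iota_D(K_D)\subset C_{\nu'}$, and for every $\gamma$ in the group that acts during sweep $g+1$,
\begin{equation}\label{form}
T_{\nu'}^\gamma\circ\iota_D(u,x,\xi)=\iota_D\big(u,\ x+t_D(\gamma,\xi)\beta(u)+\psi,\ \xi'\big),
\end{equation}
where $\psi\in\T$ and $\xi'\in\Xi$ depend only on $D,\gamma,\xi$. Moreover, if $\gamma\notin E_{\nu+1}$, then
\begin{equation}\label{slow}
\sum_D\mu\{(u,x,\xi)\in K_D:|t_D(\gamma,\xi)|<\tau_\nu\}\le\eps_g\,\mu(O_\nu)+\eps_g\sum_D\mu(K_D),
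\end{equation}
the sums being over the shells created at step $\nu$.
\end{proposition}

\begin{proof}
Consider the maps $h$ used after the creation of $D$ and before step $\nu'$. All are the identity on $D$, with at most one exception: the map of Proposition \ref{level} if $g=3n+2$, or the map \eqref{root} if $g=3n$. Both preserve $K_D$. Since $D\subset O_{\nu'}$, the inclusion follows.

At the beginning of step $\nu'$ the shell is horizontal, and the model acts on $K_D$ by
$$(u,x,\vphi,z)\mapsto(u,\ x+v_D(\gamma)\beta(u),\ \vphi+\alpha(\gamma),\ z).$$
Conjugation by the map of Proposition \ref{level} only adds a function of $\vphi$ to the second coordinate. Conjugation by \eqref{root} adds $L\beta(u)[\sin(2\pi q(\vphi+\alpha(\gamma)))-\sin(2\pi q\vphi)]$. Hence \eqref{form} holds with
$$t_D(\gamma,\xi)=v_D(\gamma)+A\cos(2\pi q\vphi+b),$$
where $A=2L\sin(\pi q\alpha(\gamma))$ if \eqref{root} was used, and $A=0$ otherwise.

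Let $\gamma\notin E_{\nu+1}$, and let $k$ be the rank at step $\nu$. Then $|v_D(\gamma)|+|A|\geq\tau'_\nu$ for all but at most $k$ of the shells created at step $\nu$. If $\gamma$ belongs to the group of step $\nu$, this is because $\gamma\notin E'_\nu$. Otherwise it follows from the choice of $L$ in Section \ref{sec.ext}; in the case of finite index we use the speeds if $\gamma\notin E''$, and \eqref{amplitude} if $\gamma\in E''$. By \eqref{small} the exceptional shells have total measure at most $\eps_g\mu(O_\nu)$. Lemma \ref{cosine} applies to the others.
\end{proof}

\section{From stretch to mixing of all orders. Proof of Theorem \ref{precise}}

The first property follows from \eqref{growth} and the subadditivity of $m\mapsto\log\|DT^{m\gamma}\|_\infty$.

For the second one, fix $f_0,\dots,f_r\in\cA$ with $\int f_0\,d\mu=0$. Let $g_0=3n+2$ be so large that $r\le g_0-1$ and all the $f_j$ belong to $\cA_{g_0-1}$. Let $\gamma_1,\dots,\gamma_r$ be any elements of $\Gamma$ outside the finite set $\bigcup_{\nu\in g_0}E_\nu$. It suffices to prove that
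\begin{equation}\label{goal}
\int f_0\prod_{j=1}^rf_j\circ T^{\gamma_j}\,d\mu=O(\eps_{g_0}).
\end{equation}
Here and below the implied constants depend only on $r$. For $g\geq g_0$ and $\nu\in g$, put
$$F_\nu=f_0\prod_{j:\ \gamma_j\in E_\nu}f_j\circ T_\nu^{\gamma_j}\in\cF_\nu,\qquad\sigma_g=\sum_{\nu\in g}\Big|\int_{C_\nu}F_\nu\,d\mu\Big|.$$

\subsection{The initial estimate}

\begin{claim}\label{c1}
$\sigma_{g_0}=O(\eps_{g_0})$.
\end{claim}

\begin{proof}
We have $F_{\nu'}=f_0$ for $\nu'\in g_0$. Let $g=g_0-1$, and let $H$ be the conjugacy at the end of sweep $g$. The sets $C_\nu$, $\nu\in g$, are the images under $H$ of the $\theta$-slabs. The sets $C_{\nu'}$, $\nu'\in g_0$, are the images under $H$ of the $s$-slabs. Therefore $\mu(C_\nu\cap C_{\nu'})=2^{-g_0}\mu(C_\nu)$.

Let $\bar f$ be equal to $\langle f_0\rangle_\nu$ on $C_\nu$, for $\nu\in g$. Since $f_0$ has zero mean,
$$\sum_{\nu'\in g_0}\Big|\int_{C_{\nu'}}\bar f\,d\mu\Big|=\Big|\int_{H(\Pi_n)}f_0\,d\mu\Big|\le\eps_{3n+3}.$$
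On the other hand, \eqref{uniform} and the inequality $|\int F|\le\|F\|_{U^g}$ give
$$\sum_D\Big|\int_{P_D}(f_0-\bar f)\,d\mu\Big|\le\eps_g,$$
where $D$ runs over the shells created in sweep $g$. Each $P_D$ lies in a single $C_{\nu'}$, and together they cover $M$ up to measure $5\eps_g$. The claim follows.
\end{proof}

\subsection{From one sweep to the next}

\begin{claim}\label{c2}
For $g\geq g_0$, we have $\sigma_{g+1}\le\sigma_g+O(\eps_g)$.
\end{claim}

\begin{proof}
Let $D$ run over the shells created in sweep $g$, and denote by $\nu$ and $\nu'$ the steps at which $D$ is created and removed. Since $P_D\subset C_{\nu'}$, \eqref{cover} gives
$$\sigma_{g+1}\le\sum_D\Big|\int_{P_D}F_{\nu'}\,d\mu\Big|+5\eps_g.$$

There are at most $r$ steps $\nu$ such that some $\gamma_j$ lies in $E_{\nu+1}\setminus E_\nu$. By \eqref{cover}, the shells created at these steps contribute at most $r\eps_g$. For the remaining shells, \eqref{close} at the steps $\nu$ and $\nu'$ shows that, uniformly on $M$,
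$$F_{\nu'}=F_\nu\,G_D+O(\eps_g),\qquad G_D=\prod_{j:\ \gamma_j\in E_{\nu'}\setminus E_{\nu+1}}f_j\circ T_{\nu'}^{\gamma_j}.$$
Write $F_\nu=\langle F_\nu\rangle_\nu+F^0_\nu$. As $|G_D|\le1$ and $P_D\subset C_\nu$, the constant terms contribute at most
$$\sum_{\nu\in g}|\langle F_\nu\rangle_\nu|\,\mu(C_\nu)=\sigma_g.$$

It remains to estimate the integrals
$$\int_{P_D}F_\nu^0\,G_D\,d\mu=\int_{\Xi^*}\Big(\int_{J\times\T}(F_\nu^0\,G_D)\circ\iota_D(u,x,\xi)\,du\,dx\Big)\,d\xi.$$
We discard the $\xi$ such that $|t_D(\gamma_j,\xi)|<\tau_\nu$ for some index $j$ that occurs in $G_D$. Summing \eqref{slow} over $\nu$ and $j$, we see that the discarded points of all the cores have total measure at most $2r\eps_g$. For the other $\xi$, \eqref{form} shows that the inner integral is of the kind treated in Proposition \ref{stretch}. We add factors equal to $1$ to have $g$ of them. By the choice of $\tau_\nu$, the inner integral is bounded in absolute value by
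$$\int_J\|F_\nu^0\circ\iota_D(u,\cdot,\xi)\|_{U^g}\,du+\eps_g|J|.$$
We integrate over $\xi$ and sum over $D$. By \eqref{uniform} the result is at most $2\eps_g$.
\end{proof}

Claims \ref{c1} and \ref{c2} give $\sigma_g=O(\eps_{g_0})$ for all $g\geq g_0$. When $g$ is large, all the $\gamma_j$ lie in $E_\nu$ for every $\nu\in g$. By \eqref{close} and \eqref{cover}, the integral in \eqref{goal} is then at most $\sigma_g+(r+5)\eps_g$ in absolute value. This proves \eqref{goal} and Theorem \ref{precise}.\hfill$\Box$

\section{The conjugacies. Proofs of Propositions \ref{removal}, \ref{level} and \ref{redistribution}}\label{sec.conj}

\subsection{A foliation of the annulus with zero averages}

To remove a twist, we need its profile $\beta$ to have zero average along the orbits of a circle action. This can be achieved after a small perturbation.

\begin{lemma}\label{annulus}
Let $\beta\in C_c^\infty(I)$ have zero integral, and view it as a function on the annulus $I\times\T$ with coordinates $(u,\vphi)$. There are $\tilde\beta\in C_c^\infty(I\times\T)$ and a smooth compactly supported area preserving isotopy $(\Phi_t)_{t\in[0,1]}$, $\Phi_0={\rm id}$, such that
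$$\int_\T\tilde\beta\circ\Phi_1(u,\vphi)\,d\vphi=0\qquad\text{for all }u\in I.$$
The function $\tilde\beta$ can be taken arbitrarily $C^\infty$ close to $\beta$, with support in a fixed compact set.
\end{lemma}

\begin{proof}
Let $J_0\subset I$ be a compact interval containing the support of $\beta$, and let $\Theta=[0,1/2]\subset\T$. For $u_0\in I$ and small $\delta>0$, the map $(u,\vphi)\mapsto(u_0+\delta\vphi,-\delta u)$ is an orientation preserving embedding of a neighborhood of $J_0\times\Theta$ in the annulus. By the disc theorem, there is a compactly supported isotopy $\Psi_t$, $\Psi_0={\rm id}$, such that $\Psi_1$ agrees with this map on $J_0\times\Theta$. Let $G$ be the first component of $\Psi_1$. Its level sets are circles that go around the annulus, and
\begin{equation}\label{turn}
G\text{ depends only on }\vphi\text{ on }J_0\times\Theta.
\end{equation}

Let $\rho(\vphi)\geq0$ be a nonzero smooth function supported in the interior of $\Theta$. The images under $G$ of $\beta\,du\,d\vphi$ and $\rho\,du\,d\vphi$ have smooth densities $m$ and $m_0$ on $I$. The first has compact support. The second is positive, because each level circle meets $\{\rho>0\}$. The function $w=\rho\cdot(m/m_0)\circ G$ is thus smooth and compactly supported, and for every bounded function $f$ on $I$,
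\begin{equation}\label{balance}
\iint w\,f(G)\,du\,d\vphi=\iint\beta\,f(G)\,du\,d\vphi.
\end{equation}

We now expand $\Theta$ until it fills most of the circle. Let $\rho_1$ be a smooth probability density on $\T$ that is positive exactly on the interior of $\Theta$. For $0<\eps<1$, let $\kappa_\eps$ be the circle diffeomorphism with $\kappa_\eps(0)=0$ and $\kappa_\eps'=\eps+(1-\eps)\rho_1$. We let it act on the annulus through the second coordinate. Define
$$\tilde\beta=\beta-\eps\,\Big(\frac{w}{\kappa_\eps'}\Big)\circ\kappa_\eps^{-1},\qquad\tilde G=G\circ\kappa_\eps^{-1}.$$
Near the support of $\rho$, the maps $\kappa_\eps$ converge in $C^\infty$ to an embedding as $\eps\to0$. Hence $\tilde\beta\to\beta$ in $C^\infty$, with supports in a fixed compact set. A change of variables gives
$$\iint\tilde\beta\,f(\tilde G)\,du\,d\vphi=\eps\iint(\beta-w)f(G)\,du\,d\vphi+(1-\eps)\iint\beta(u)\rho_1(\vphi)f(G)\,du\,d\vphi.$$
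The first term vanishes by \eqref{balance}. The second vanishes by \eqref{turn}, since $\int\beta=0$.

It remains to straighten the levels of $\tilde G$ by an area preserving map. The function $\tilde G$ is the first component of $\tilde\Psi_1$, where $\tilde\Psi_t=\kappa_\eps\Psi_t\kappa_\eps^{-1}$. Let $a_t(u,\vphi)$ be the Jacobian of $\tilde\Psi_t^{-1}$, let $\bar a_t(u)$ be its average in $\vphi$, and let $u_-=\inf I$. The formula
$$\Delta_t(u,\vphi)=\Big(u_-+\int_{u_-}^u\bar a_t(u')\,du',\ \ \frac1{\bar a_t(u)}\int_0^\vphi a_t(u,\vphi')\,d\vphi'\Big)$$
defines an isotopy of the annulus with Jacobian $a_t$ and $\Delta_0={\rm id}$. It is the identity near both ends, because $\tilde\Psi_t$ is. So $\Phi_t=\tilde\Psi_t^{-1}\circ\Delta_t^{-1}$ is compactly supported and preserves area. The function $\tilde G\circ\Phi_1$ is the first component of $\Delta_1^{-1}$, hence a diffeomorphism of $I$ applied to $u$. It follows that $\tilde\beta\circ\Phi_1$ is orthogonal to all bounded functions of $u$.
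\end{proof}

\subsection{Proof of Proposition \ref{removal}}

We write a shear as a limit of conjugates of rotations, in the way the horocycle flow is obtained in \cite[Section 2]{FK1}. On $D$ we have
$$S^\gamma(u,x,\vphi,z)=(u,\ x+v(\gamma)\beta(u)\chi(z),\ \vphi+\alpha(\gamma),\ z),\qquad v=v_D.$$
Fix $q\geq1$ with $q\alpha(\Lambda)\subset\Z$, and take $\tilde\beta$ and $\Phi_t$ from Lemma \ref{annulus}. Let $\tilde S$ be obtained from $S$ by replacing $\beta(u)\chi(z)$ in this formula with
$$b(u,\vphi,z)=\tilde\beta(u,q\vphi)\chi(z).$$
It is an action, because $b$ is $1/q$-periodic in $\vphi$, and it is as close to $S$ as we wish. We fix $\tilde\beta$ and approximate $\tilde S$.

Lift $\Phi_t$ through the covering $(u,\vphi)\mapsto(u,q\vphi)$ to an isotopy $\hat\Phi_t$ that starts at the identity. It is compactly supported, preserves area, and commutes with $\vphi\mapsto\vphi+1/q$. Take $\hat\chi\in C_c^\infty(Z,[0,1])$ equal to $1$ on the support of $\chi$. Let $\Phi\in\cD$ be the map supported in $D$ that acts by $\hat\Phi_{\hat\chi(z)}$ on $(u,\vphi)$ and fixes $x$ and $z$. We have $b\circ\Phi=(\tilde\beta\circ\Phi_1)(u,q\vphi)\chi(z)$. By Lemma \ref{annulus}, the function
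$$a(u,\vphi,z)=\int_0^\vphi b\circ\Phi(u,\vphi',z)\,d\vphi'$$
is $1/q$-periodic in $\vphi$. It is smooth and supported in $D$.

For rational $\eta>0$ let $h_\eta=\exp(\eta^{-1}a\,\partial_x)$. Let $S_\eta$ be the model obtained from $S$ by deleting $D$ and replacing $\alpha$ with $\alpha+\eta v$. On $D$, the map $h_\eta S_\eta^\gamma h_\eta^{-1}$ adds $\alpha(\gamma)+\eta v(\gamma)$ to $\vphi$. By the periodicity of $a$, it adds to $x$ the quantity
$$\frac{a(u,\vphi+\eta v(\gamma),z)-a(u,\vphi,z)}{\eta},$$
which tends to $v(\gamma)\,b\circ\Phi$ in $C^\infty$ as $\eta\to0$. Since $\Phi$ commutes with $\vphi\mapsto\vphi+\alpha(\gamma)$, the limit map on $D$ is $\Phi^{-1}\tilde S^\gamma\Phi$. Outside a fixed invariant compact subset of $D$, the maps $\Phi$ and $h_\eta$ are the identity and $S_\eta^\gamma\to S^\gamma=\tilde S^\gamma$. Therefore
$$(\Phi h_\eta)\,S_\eta\,(\Phi h_\eta)^{-1}\longrightarrow\tilde S\qquad\text{as }\eta\to0,$$
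and we take $h=\Phi h_\eta$ and $S'=S_\eta$ with $\eta$ small.\hfill$\Box$

\subsection{Proof of Proposition \ref{level}}

Since $c_n$ has zero mean, it has a primitive $\hat c_n\in C^\infty(\T)$. For rational $\eta>0$ put, in the coordinates of $V_n$,
$$h_\eta=\exp\big(\eta^{-1}\chi_n(s,\zeta)\,\hat c_n(\theta)\,\partial_y\big).$$
This map has the required form on each shell, because $\chi_n=1$ there. Let $S_\eta$ be the model of level $n+1$ with the same shells and speeds as $S$, and with $\eta\alpha$ in place of $\alpha$. Write $\sum_Dv_D(\gamma)X_D=a_\gamma(s,\zeta)\partial_y$. By \eqref{next}, the map $h_\eta S_\eta^\gamma h_\eta^{-1}$ sends $(s,y,\theta,\zeta)\in V_n'$ to
$$\Big(s,\ \ y+a_\gamma(s,\zeta)+\chi_n(s,\zeta)\frac{\hat c_n(\theta+\eta\alpha(\gamma))-\hat c_n(\theta)}{\eta},\ \ \theta+\eta\alpha(\gamma),\ \ \zeta\Big).$$
This tends to $S^\gamma$ in $C^\infty$ as $\eta\to0$. Outside the compact invariant subset of $V_n'$ where $(s,\zeta)\in\operatorname{supp}\chi_n$, the same map equals $\exp(\eta\alpha(\gamma)Y_{n+1})$. It tends there to the identity, which is again $S^\gamma$.\hfill$\Box$

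\subsection{Proof of Proposition \ref{redistribution}}

An open subset of full measure in $O$ has coordinates in $B\times\T$, where $B$ is an open box of dimension $d-1$ and $Y_n$ is the unit field along $\T$. For a slab this is clear, and for a horizontal shell we delete $\{x=0\}$. Let $R$ be the rotation by $1/q$ along $\T$, and let $A=B\times[0,1/q)$. Let $\cG$ be the group of measure preserving bijections of $B\times\T$ (mod $0$) that commute with $R$, with the topology of convergence in measure.

\begin{claim}
The compactly supported smooth diffeomorphisms in $\cG$ are dense in $\cG$.
\end{claim}

\begin{proof}
Their closure is a subgroup. It is classical that a measure preserving bijection of an open box of dimension at least two is a limit in measure of compactly supported volume preserving diffeomorphisms (see \cite{AK,BG}). So the closure contains the elements of $\cG$ that preserve $A$. It also contains the shears $(b,t)\mapsto(b,t+w(b))$ with $w$ measurable, as we see by smoothing $w$.

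Any element of $\cG$ is the product of an element that preserves $A$ and a map $p\mapsto R^{j(p)}p$, where $j$ is $R$-invariant with values in $\Z/q\Z$. The latter map is conjugate to a shear by an element that preserves $A$. Indeed, it suffices to send the level sets of $j$ in $A$ to sets $B_i\times[0,1/q)$ of the same measures.
\end{proof}

For $p\in K_D\cap O$ and $a\in\T^r$, let $p_\omega$ be the point obtained from $p$ by adding $\omega\cdot a$ to its $x$ coordinate. Consider the nonnegative quantity
$$Q(h)=\sum_{F\in\cF}\sum_D\int_{K_D\cap O}\|F\circ h\|_r^{2^r}\,d\mu=\sum_{F\in\cF}\sum_D\int_{K_D\cap O}\int_{\T^r}\prod_{\omega\in\{0,1\}^r}F(hp_\omega)\,da\,d\mu(p).$$
It is continuous on $\cG$, since $F$ is bounded and $h\mapsto F\circ h\in L^1$ is continuous. By the claim and H\"older's inequality, it is enough to find $h\in\cG$ with $Q(h)$ arbitrarily small. We choose $h$ at random.

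Cut $A$ into $N$ congruent boxes, with diameters that tend to $0$ as $N\to\infty$. Let $A_1,\dots,A_N$ be their saturations under $R$. Identify each $A_i$ with the compact group $\T^d\times\Z/q\Z$, on which $R$ acts as a translation. Take a uniform random permutation $\pi$ of $\{1,\dots,N\}$, and let $h$ send $A_i$ to $A_{\pi(i)}$ by a Haar distributed translation, all choices being independent. Then $h\in\cG$.

For almost every $(p,a)$ the $2^r$ points $p_\omega$ lie in distinct $R$-orbits, hence in distinct sets $A_i$ when $N$ is large. Their images under $h$ then have the law of $2^r$ independent uniform points of $O$, conditioned to lie in distinct sets $A_i$. The conditioning event has probability at least $1-4^r/N$. As $F$ has zero mean, the expectation of $\prod_\omega F(hp_\omega)$ tends to $0$. By dominated convergence the expectation of $Q(h)$ tends to $0$ as well, which ends the proof.\hfill$\Box$

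\end{document}
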